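# Ellipticity and Hodge–Riemann positivity on irreducible quantum flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dolbeault–Dirac operator of every irreducible quantum flag manifold has compact resolvent, and we find the exact order of growth of its eigenvalues. We also prove that the Heckenberger–Kolb calculus carries a positive definite Kähler structure. Both results hold in all Lie types and for all positive $q\neq1$, and together they settle conjectures of Ó Buachalla. The resulting spectral triples are compact quantum metric spaces. Their spectral dimension, weighted by quantum dimension, is the classical dimension.

## 1. Introduction

Let $q>0$, $q\ne1$, and let $B=\mathcal O_q(G/L)$ be an irreducible quantum flag manifold of complex dimension $M$. Thus $B$ deforms a Grassmannian, a quadric, a Lagrangian Grassmannian, a spinor variety, the Cayley plane or the Freudenthal variety. Heckenberger and Kolb [HK1, HK2] constructed its canonical de Rham complex $\Omega^{\bullet,\bullet}$.

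Ó Buachalla [O] conjectured that this complex has a Kähler structure, and that the associated operator $\bar\partial+\bar\partial^*$ defines a spectral triple. The missing axiom is compactness of the resolvent, a problem that goes back to Krähmer [K] (see also [KT]). The best previous results are as follows.

* **Compact resolvent** was known for the Podleś sphere [DS], for quantum projective spaces [DD, DOS1], and for the single space of type $B_2=C_2$ [M2, DOW]. For general quadrics the Laplacian had been analysed on functions [DG]. The classical proof uses Parthasarathy's formula, whose direct quantum analogue fails in general [M1]. For arbitrary $G/L$, Das, Ó Buachalla and Somberg obtained a spectral gap and the Fredholm property, for $q$ near $1$ and after twisting by a negative line bundle [DOS2, DOS3]. (The isospectral Dirac operators of [NT1] are different operators.)
* **The Lefschetz isomorphisms** were known in general for all but finitely many $q$ [M3]. Positivity of the metric was known for $q$ near $1$ [DOS2, §5.7]. Positivity for all $q$ is posed as a problem in [DOS2, §5.10].
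* **Connes' distance** was known to induce the weak-$*$ topology for the Podleś sphere [AK] and for quantum projective spaces [MK].

Normalise the invariant form so that the highest root $\theta$ has $(\theta,\theta)=2$. Any other normalisation replaces $q$ by a power. For a dominant weight $\lambda$ put
$$|\lambda|=(\lambda,\theta),\qquad \hat q=\max(q,q^{-1}),\qquad N_\lambda=\hat q^{\,|\lambda|/2}.$$
The following results hold for every irreducible $G/L$ and every positive $q\neq 1$.

**Theorem A.** *Let $\mathcal F$ be a covariant holomorphic module over $B$. Give each $\Omega^{0,k}\otimes_B\mathcal F$ any covariant positive definite Hermitian metric, and let $D_{\mathcal F}=\bar\partial_{\mathcal F}+\bar\partial_{\mathcal F}^*$. There are constants $c,C>0$ such that, for all but finitely many $\lambda$,*
$$cN_\lambda\|x\|\le\|D_{\mathcal F}x\|\le CN_\lambda\|x\|$$
*for all $x$ in the $\lambda$-isotypic component. Hence $D_{\mathcal F}$ has compact resolvent, and $(B,L^2(\Omega^{0,\bullet}\otimes_B\mathcal F),D_{\mathcal F})$ is an even spectral triple.*

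*The untwisted operator $D$ has kernel $\mathbb C1$. So it has index one, and its $K$-homology class is nonzero.*

**Theorem B.** *Let $\kappa$ be a nonzero real invariant $(1,1)$-form. Then $\kappa^{M-k}:\Omega^k\to\Omega^{2M-k}$ is bijective for all $k\le M$. For one of the two signs, $(\Omega^{\bullet,\bullet},\pm\kappa)$ is a positive definite Kähler structure.*

In particular, Theorem A applies to the Kähler metric, which proves the conjectures of [O].

**Theorem C.** *Connes' distance associated with $D$ induces the weak-$*$ topology on the state space of the $C^*$-completion of $B$.*

**Corollary D.** *Let $n(T)$ count the eigenvalues of $|D|$ in $[0,T]$, with multiplicity. Let $n_q(T)$ be the same count with each irreducible representation weighted by its quantum dimension instead of its dimension. As $T\to\infty$,*
$$n(T)\asymp(\log T)^{2M},\qquad n_q(T)\asymp T^{2M}.$$

For projective spaces the weighted spectral dimension was found in [M4].

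**Method.** For Theorem A we never compute $D^2$. The quantum Casimir of the adjoint representation is a differential operator of order four, and it has size $N_\lambda^4$. We show that it is homotopic to a scalar through a homotopy of order three, which forces $|D|\gtrsim N_\lambda^4/N_\lambda^3$. This is a quantitative form of the idea behind the Casselman–Osborne lemma [CO].

Theorem B adapts the classical alternation between Hodge–Riemann relations and Lefschetz isomorphisms, as in Timorin [Ti]. An induction on bidegree replaces restriction to hyperplanes. Theorem C uses Berezin transforms, as in [AKK, MK], with an estimate supplied by the same Casimir.

## 2. Setting

Constants $c,C>0$ may change from line to line. They never depend on $\lambda$, nor on the integer $n$ of Section 5.

### 2.1. The quantum group

See [NT2] for the material of this subsection. The Hopf $*$-algebra $U=U_q(\mathfrak g)$ has generators $E_i,F_i,K_i^{\pm1}$, with
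$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i,\qquad K_i^*=K_i.$$
The element $K_\nu$ acts on vectors of weight $\mu$ by $q^{(\nu,\mu)}$. The irreducible unitary module of highest weight $\lambda$ is $V_\lambda$.

The algebra $A=\mathcal O_q(G)$ is spanned by the matrix coefficients $t_{w,v}(u)=\langle w,uv\rangle$. It is a $U$-module algebra under $u\triangleright t_{w,v}=t_{w,uv}$. Let $h$ be the Haar state. The decomposition $A=\bigoplus_\lambda\overline{V_\lambda}\otimes V_\lambda$ is orthogonal for $\langle a,a'\rangle=h(a^*a')$, and
$$h(t_{w,v}^*\,t_{w',v'})=\frac{\langle w',K_{2\rho}w\rangle\,\langle v,v'\rangle}{\dim_qV_\lambda}.\tag{1}$$
On $A$ we write $\|\cdot\|_2$ for this Hilbert norm and $\|\cdot\|$ for the reduced $C^*$-norm.

Fix a simple root $\alpha_s$ with coefficient $1$ in $\theta$. It is a long root. Let $\varpi$ be its fundamental weight, and call $\ell(\nu)=(\varpi,\nu)$ the *level* of a weight $\nu$. Roots have level $-1$, $0$ or $1$, and $M$ of them have level $1$.

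Let $U_L$ be generated by all $K_i^{\pm1}$ and by $E_j,F_j$ for $j\ne s$. Let $U_P$ be generated by $U_L$ and $E_s$. Then $B$ is the algebra of $U_L$-invariants of $A$.

The letter $W$ always denotes a finite-dimensional weight module over $U_L$ with integral weights. Such modules are semisimple, and the level is constant on each irreducible one. Branching and tensor product multiplicities are the same as for $q=1$.

### 2.2. The nilradicals

With $\operatorname{ad}(u)X=u_{(1)}XS(u_{(2)})$, put
$$\mathfrak u_+=\operatorname{ad}(U_L)E_s,\qquad \mathfrak u_-=\operatorname{ad}(U_L)(F_sK_s),\qquad \mathfrak p=\mathfrak u_+\oplus\mathfrak u_-.$$
Write $q_i=q^{(\alpha_i,\alpha_i)/2}$. The Hopf $*$-isomorphism $U_{q^{-1}}(\mathfrak g)\to U_q(\mathfrak g)$ given by
$$K_i\mapsto K_i,\qquad E_i\mapsto q_i^{-1}F_iK_i,\qquad F_i\mapsto q_iK_i^{-1}E_i\tag{2}$$
preserves $U_L$ and exchanges $\mathfrak u_+$ and $\mathfrak u_-$.

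We use the following facts. They come from [Z], [KT, §§3–4] and the PBW theorem.

**(F1)** The modules $\mathfrak u_\pm$ are irreducible, mutually dual and of dimension $M$. They generate graded subalgebras $\mathcal S_\pm=\bigoplus_a\mathcal S_\pm^a$ of $U$. These are Koszul algebras with Hilbert series $(1-t)^{-M}$, and their quadratic duals are Frobenius algebras with top degree $M$.

**(F2)** Multiplication gives bijections
$$\mathcal S_+\otimes U_L\to U_P,\qquad \mathcal S_-\otimes U_L\to\langle U_L,F_s\rangle,\qquad \mathcal S_-\otimes U_P\to U.$$

Let $J_2$ be the kernel of the multiplication map $\mathfrak u_+\otimes\mathfrak u_+\to U$. Put $J_0=\mathbb C$, $J_1=\mathfrak u_+$ and
$$J_k=\bigcap_i\mathfrak u_+^{\otimes i}\otimes J_2\otimes\mathfrak u_+^{\otimes(k-2-i)},\qquad W_k=J_k\otimes W.$$
By (F1), $\dim J_k=\binom Mk$, and the Koszul complex $\mathcal S_+\otimes J_\bullet$ is a resolution of $\mathbb C$.

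### 2.3. Bundles and forms

Put $\Gamma(W)=\operatorname{Hom}_{U_L}(W,A)$. This is a $B$-bimodule and a left $A$-comodule. Takeuchi's equivalence [DOS2, Appendix A] says the following.

* Every finitely generated covariant $B$-module has the form $\Gamma(W)$.
* Covariant $B$-linear maps $\Gamma(W)\to\Gamma(W')$ are precompositions with $U_L$-maps $W'\to W$.
* Multiplication in $A$ identifies $\Gamma(W)\otimes_B\Gamma(W')$ with $\Gamma(W\otimes W')$.
* The *fibre* $\Gamma(W)/B^+\Gamma(W)$, where $B^+=B\cap\ker\varepsilon$, is identified with $W^*$ by $[\phi]=\varepsilon\circ\phi$.

Covariant positive definite Hermitian metrics correspond to invariant inner products on the fibre [DOS2, §4.2]. As in [DOS3], we take them linear in the second variable. They have the form
$$g(\phi,\psi)=\sum_i\phi(w_i)^*\psi(w_i)\in B\tag{3}$$
for a suitable basis $(w_i)$ of $W$. The $L^2$ inner product is $h\circ g$.

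Define
$$\nabla:\Gamma(W)\to\Gamma(\mathfrak p\otimes W),\qquad(\nabla\phi)(X\otimes w)=X\triangleright\phi(w).$$
For $X\in\mathfrak p$ we have $\Delta X\in X\otimes1+U_L\otimes\mathfrak p$. Hence
$$X\triangleright(ba)=(X\triangleright b)a+b(X\triangleright a)\qquad(b\in B,\ a\in A),\tag{4}$$
and so $\nabla(b\phi)=\nabla b\otimes\phi+b\nabla\phi$.

By [HK1], $B$ has exactly two irreducible finite-dimensional covariant first order calculi. They must be the two nonzero derivations $\nabla:B\to\Gamma(\mathfrak u_\pm)$. Thus $\Omega^1=\Gamma(\mathfrak p)$ and $db=\nabla b$. We take $\Omega^{0,1}=\Gamma(\mathfrak u_+)$; by (2), this also covers the opposite complex structure. We need one more fact [HK2, Proposition 3.11], [M3].

**(F3)** The calculus $\Omega^\bullet$ is the maximal prolongation of $\Omega^1$. It is a bigraded $*$-calculus. Its fibre $\Lambda=\Omega/B^+\Omega$ satisfies $\dim\Lambda^{a,b}=\binom Ma\binom Mb$. Multiplication gives isomorphisms
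$$\Lambda^{a,0}\otimes\Lambda^{0,b}\cong\Lambda^{a,b}\cong\Lambda^{0,b}\otimes\Lambda^{a,0}.$$

The following description is essentially known [KT, Ta]. We prove it to fix conventions.

**Lemma 1.** *(a) The algebra $\Lambda$ is the quotient of the tensor algebra of $\mathfrak p^*$ by the quadratic relations*
$$[\nabla db]:\ X\otimes X'\mapsto b(XX')\qquad(b\in B).$$

*(b) We have $\Omega^{0,k}\otimes_B\Gamma(W)=\Gamma(W_k)$. Put $\bar\partial_W\phi=(\nabla\phi)|_{W_{k+1}}$. For any covariant holomorphic structure on $\mathcal F=\Gamma(W)$, the difference $\bar\partial_{\mathcal F}-\bar\partial_W$ is covariant and $B$-linear. It vanishes if $W$ is irreducible.*

*Proof.* Write $\Omega^k=\Gamma(T_k)$ with $T_k\subset\mathfrak p^{\otimes k}$, so that the wedge product is restriction to $T_k$. The map $d-\wedge\circ\nabla:\Omega^1\to\Omega^2$ is covariant and $B$-linear. It vanishes, because levels are even in $T_2$ and odd in $\mathfrak p$. So $d^2b=0$ shows that $[\nabla db]$ is a relation.

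Conversely, the relations of the maximal prolongation are generated by the elements $\sum da_i\otimes db_i$ with $\sum a_i\,db_i=0$. Applying $\nabla$ to the last equation gives
$$\Big[\sum da_i\otimes db_i\Big]=-\sum\varepsilon(a_i)[\nabla db_i].$$
This proves (a).

By (a), $J_k\subset T_k\cap\mathfrak u_+^{\otimes k}$. Both spaces have dimension $\binom Mk$, so $\Omega^{0,k}=\Gamma(J_k)$. The operators $\bar\partial_{\mathcal F}$ and $\bar\partial_W$ obey the same left Leibniz rule. Their difference is therefore induced by $U_L$-maps $W_{k+1}\to W_k$. If $W$ is irreducible, these two modules have different levels, and the maps vanish. ∎

## 3. Ellipticity

By (1) and (3), the twisted Dolbeault complex is an orthogonal sum of Hilbert space tensor products,
$$\Gamma(W_\bullet)=\bigoplus_\lambda\overline{V_\lambda}\otimes C_\lambda^\bullet,\qquad C^k_\lambda=\operatorname{Hom}_{U_L}(W_k,V_\lambda).$$
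The norm on $C_\lambda^k$ is $\|\phi\|^2=\sum_i\|\phi(w_i)\|^2$, for a basis of $W_k$ that does not depend on $\lambda$. The differentials and their adjoints act on the factor $C^\bullet_\lambda$. Precomposition with a fixed $U_L$-map is bounded uniformly in $\lambda$.

### 3.1. Each derivative costs a factor $N_\lambda$

**Lemma 2.** *(a) If $v\in V_\lambda$ has weight $\nu$, then $\|E_sv\|$ and $\|F_sK_sv\|$ are at most $Cq^{(\nu,\alpha_s)/2}N_\lambda\|v\|$.*

*(b) Fix $W$, $w\in W$ and $X_1,\dots,X_r\in\mathfrak p$. Then*
$$\|X_1\cdots X_r\phi(w)\|\le CN_\lambda^r\|\phi\|\qquad\text{for all }\phi\in\operatorname{Hom}_{U_L}(W,V_\lambda).$$

*Proof.* (a) Put $m=(\nu,\alpha_s)$. Then
$$\|E_sv\|^2=q^{m+2}\langle v,F_sE_sv\rangle,\qquad\|F_sK_sv\|^2=q^m\langle v,E_sF_sv\rangle.$$
Decompose $V_\lambda$ orthogonally under the copy of $U_q(\mathfrak{sl}_2)$ attached to $\alpha_s$. Each highest weight $p$ satisfies $p\le|\lambda|$, since $\alpha_s$ is Weyl conjugate to $\theta$. On the weight $m$ space of such a summand, $F_sE_s$ and $E_sF_s$ act by
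$$\Big[\frac{p\mp m}2\Big]_q\Big[\frac{p\pm m}2+1\Big]_q\le\frac{\hat q^{\,p+1}}{(q-q^{-1})^2}\le CN_\lambda^2.$$

(b) Let $X=\operatorname{ad}(u)X_0$, with $u\in U_L$ and $X_0\in\{E_s,F_sK_s\}$. Then
$$X\phi(w)=\sum u_{(1)}X_0\,\phi(S(u_{(2)})w).$$
Since $W$ has finitely many weights, (a) bounds each vector $X_0\phi(S(u_{(2)})w)$ by $CN_\lambda\|\phi\|$.

These vectors lie in the image of the $U_L$-map $\nabla\phi:\mathfrak p\otimes W\to V_\lambda$. On that image, the norm of $u_{(1)}$ is at most its largest norm on the finitely many irreducible unitary modules occurring in $\mathfrak p\otimes W$. This proves the case $r=1$, that is, $\|\nabla\phi\|\le CN_\lambda\|\phi\|$. For general $r$, apply this case to $\phi,\nabla\phi,\dots,\nabla^{r-1}\phi$. ∎

### 3.2. The adjoint Casimir

Let $(v_i)$ be an orthonormal weight basis of $V_\theta$, with weights $\nu_i$. By the triangular form of the universal $R$-matrix [NT2, Chapter 2], it acts on $V_\theta\otimes V_\lambda$ by
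$$\mathcal R(v_j\otimes x)=\sum_iv_i\otimes K_{\nu_i}e_{ij}x.$$
Here $e_{ij}$ is a polynomial in the generators $E_k$, of weight $\nu_j-\nu_i$ and independent of $\lambda$. If $\nu_i=\nu_j$, then $e_{ij}=\delta_{ij}$.

Since $\mathcal R\Delta=\Delta^{\rm op}\mathcal R$, the operator $\mathcal R^*\mathcal R$ is a module map. Its partial quantum trace over $V_\theta$ is therefore a central element of $U$, namely
$$z=\sum_{i,j}q^{2(\rho,\nu_j)}\,e_{ij}^*K_{2\nu_i}e_{ij}.\tag{5}$$
On any highest weight module of highest weight $\mu$, finite-dimensional or not, $z$ acts by
$$\chi_\mu=\sum_jq^{2(\mu+\rho,\nu_j)}=\operatorname{rank}\mathfrak g+\sum_{\alpha>0}\big(q^{2(\mu+\rho,\alpha)}+q^{-2(\mu+\rho,\alpha)}\big).\tag{6}$$
For dominant $\lambda$, the term $\alpha=\theta$ gives
$$\chi_\lambda\ge N_\lambda^4.\tag{7}$$

Let $Y\subset U$ be the span of the words in the generators that contain $F_s$ at most twice. It is a $U_P$-bimodule. Since $\ell(\nu_j-\nu_i)\le2$, formula (5) shows that $z\in Y$.

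Moving the letters $E_i$ to the right in a word never increases the number of letters $F_s$. So (F2) gives
$$Y=(\mathcal S_-^0\oplus\mathcal S_-^1\oplus\mathcal S_-^2)\otimes U_P.\tag{8}$$
In particular, as a right $U_P$-module, $Y$ is free and is a direct summand of $U$.

### 3.3. A homotopy of order three

**Proposition 3.** *Let $W$ be irreducible with highest weight $\mu$. For each $\lambda$ there is an operator $H$ of degree $-1$ on $C_\lambda^\bullet$ with*
$$\bar\partial_WH+H\bar\partial_W=\chi_\lambda-\chi_\mu,\qquad\|H\|\le CN_\lambda^3.$$

*Proof.* Put $Q_k=U_P\otimes_{U_L}W_k$, and define $\delta:Q_k\to Q_{k-1}$ by
$$\delta(u\otimes X_1\otimes\cdots\otimes X_k\otimes w)=uX_1\otimes X_2\otimes\cdots\otimes X_k\otimes w.$$
This is well defined because $uX=\sum(\operatorname{ad}(u_{(1)})X)u_{(2)}$.

By (F2), $Q_\bullet$ is the Koszul complex of $\mathcal S_+$ tensored with $W$. It therefore resolves $W$, regarded as a $U_P$-module on which $\mathfrak u_+$ acts by zero.

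We work in the category of $U_P$-modules that are sums of finite-dimensional weight modules over $U_L$. Each $Q_k$ is projective there, by semisimplicity over $U_L$. By (8), the complex
$$Q'_\bullet=Y\otimes_{U_P}Q_\bullet$$
resolves $Y\otimes_{U_P}W$, and it is a subcomplex of $P_\bullet=U\otimes_{U_P}Q_\bullet$. It lies in our category, because as a $U_L$-module
$$Q'_k=\bigoplus_{a\le2,\ b\ge0}\mathcal S_-^a\otimes\mathcal S_+^b\otimes W_k.\tag{9}$$

Since $z$ is central and lies in $Y$, the formula $x\mapsto(z-\chi_\mu)\otimes x$ defines a $U_P$-linear chain map $Q_\bullet\to Q'_\bullet$. In degree zero homology it induces
$$W\to Y\otimes_{U_P}W\subset U\otimes_{U_P}W,\qquad w\mapsto(z-\chi_\mu)\otimes w.$$
This map is zero, because $U\otimes_{U_P}W$ is a highest weight module of highest weight $\mu$.

By the comparison theorem for projective resolutions, the chain map has a $U_P$-linear null-homotopy $\eta:Q_k\to Q'_{k+1}$. Extend $\eta$ to a $U$-linear map $P_k\to P_{k+1}$. Then
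$$\delta\eta+\eta\delta=z-\chi_\mu\quad\text{on }P_\bullet.$$
Now $C_\lambda^k=\operatorname{Hom}_U(P_k,V_\lambda)$, and $\bar\partial_W$ is precomposition with $\delta$. Let $H$ be precomposition with $\eta$. The homotopy identity follows.

It remains to bound $H$. The map $\eta$ preserves weights, and the level of $W_{k+1}$ exceeds that of $W_k$ by one. So only the summands with $b=a-1$ in (9) can meet $\eta(1\otimes W_k)$, that is,
$$\eta(1\otimes W_k)\subset\big(\mathcal S_-^1\oplus\mathcal S_-^2\mathcal S_+^1\big)\otimes W_{k+1}.$$
Thus $(H\phi)(w)$ is a finite sum of terms $X_1\cdots X_r\phi(w')$ with $r\le3$, where the $X_i$ and $w'$ do not depend on $\lambda$. Lemma 2(b) gives the bound. ∎

### 3.4. Proof of Theorem A

The upper bound follows from Lemmas 1(b) and 2(b).

For the lower bound, split $W$ into irreducible summands. On each summand, divide the operator of Proposition 3 by $\chi_\lambda-\chi_\mu$. By (7), for all but finitely many $\lambda$ this gives an operator $H'$ on $C_\lambda^\bullet$ with
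$$\bar\partial_WH'+H'\bar\partial_W=1,\qquad\|H'\|\le C/N_\lambda.$$
Hence, for $x\in C^\bullet_\lambda$,
$$\|x\|^2=\langle\bar\partial_W^*x,H'x\rangle+\langle x,H'\bar\partial_Wx\rangle\le\frac C{N_\lambda}\|x\|\big(\|\bar\partial_W^*x\|+\|\bar\partial_Wx\|\big).$$
Since $\bar\partial_W^2=0$, the vectors $\bar\partial_Wx$ and $\bar\partial_W^*x$ are orthogonal. Therefore $\|(\bar\partial_W+\bar\partial_W^*)x\|\ge cN_\lambda\|x\|$.

By Lemma 1(b), $D_{\mathcal F}$ is a bounded perturbation of $\bar\partial_W+\bar\partial_W^*$. Only finitely many $\lambda$ have $N_\lambda$ below a given bound, so the lower bound holds for $D_{\mathcal F}$ too.

The operator $D_{\mathcal F}$ is an orthogonal sum of finite-dimensional symmetric blocks whose least singular values tend to infinity. It is therefore essentially self-adjoint with compact resolvent. It is odd for the parity of the form degree.

By (3), $B$ acts by a bounded $*$-representation. By (4), $[\bar\partial_{\mathcal F},b]$ is a finite matrix of left multiplications by elements of $A$, so it is bounded. Hence $[\bar\partial_{\mathcal F}^*,b]=-[\bar\partial_{\mathcal F},b^*]^*$ is bounded as well.

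Finally let $W=\mathbb C$. For $\lambda\ne0$, formula (6) gives $\chi_\lambda>\chi_0$, so $C_\lambda^\bullet$ is exact by Proposition 3. For $\lambda=0$, comparing levels gives $C_0^k=0$ for $k>0$. Thus $\ker D=\mathbb C1$. ∎

### 3.5. Proof of Corollary D

Let $\mathsf d$ denote either $\dim$ or $\dim_q$, and put
$$\mathsf d_W(r)=\sum_{|\lambda|\le r}\mathsf d(V_\lambda)\dim\operatorname{Hom}_{U_L}(W,V_\lambda).$$
By the multiplicity formula of [PRV], the multiplicity of $V_\lambda$ in $V_{n\varpi}\otimes V_{n\varpi}^*$ is the dimension of the space of $L$-invariant vectors of $V_\lambda$ killed by $E_s^{n+1}$. If $|\lambda|\le2n$, the last condition is automatic. If $|\lambda|>2n$, then $\lambda$ is not a weight of the tensor product. Hence
$$\mathsf d_{\mathbb C}(2n)=\mathsf d(V_{n\varpi})^2.$$
By Weyl's formula, this is $\asymp n^{2M}$ for $\mathsf d=\dim$, and $\asymp\hat q^{\,2nM}$ for $\mathsf d=\dim_q$.

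Embed $J=\bigoplus_kJ_k$ in a finite-dimensional $U$-module $V$. Then
$$\dim\operatorname{Hom}_{U_L}(J,V_\lambda)\le\sum_\mu[V\otimes V_\mu:V_\lambda]\,\dim V_\mu^{U_L}.$$
Only weights with $|\mu|\le|\lambda|+r_0$ contribute, for a constant $r_0$. Since $J_0=\mathbb C$, we obtain
$$\mathsf d_{\mathbb C}(r)\le\mathsf d_J(r)\le\mathsf d(V)\,\mathsf d_{\mathbb C}(r+r_0).$$
By Theorem A, for large $T$ the counting function lies between the two values $\mathsf d_J(2\log_{\hat q}T\pm C)$. ∎

## 4. The Hodge–Riemann relations

In this section $q$ ranges over all of $(0,\infty)$. At $q=1$ we use the classical objects, so that $\Lambda$ is the exterior algebra of $\mathfrak p^*$. Lemma 1(a) still holds there, since the relations it lists are exactly the symmetric bilinear forms.

By (F1) and (F3), the invariant $(1,1)$-forms make up a line. Let $\kappa$ be a real generator. It is closed, because $T_3$ has odd levels and so there are no invariant $3$-forms. As an element of $\Gamma(T_2)$ it takes scalar values, so it commutes with $B$. Differentiating $b\kappa=\kappa b$ shows that it is central. We also write $\kappa$ for its class in $\Lambda$.

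**Lemma 4.** *If $0\neq\alpha\in\Lambda^{a,b}$, there are $x\in\Lambda^{M-a,0}$ and $y\in\Lambda^{0,M-b}$ with $yx\alpha\ne0$.*

*Proof.* By Lemma 1(b), (2) and (F1), the algebras $\Lambda^{\bullet,0}$ and $\Lambda^{0,\bullet}$ are Frobenius. Using $\Lambda^{a,b}\cong\Lambda^{a,0}\otimes\Lambda^{0,b}$, choose $x$ with $x\alpha\neq0$. Then use $\Lambda^{M,b}\cong\Lambda^{0,b}\otimes\Lambda^{M,0}$ to choose $y$. ∎

**Lemma 5.** *For $q$ near any $q_0>0$, the spaces $\Lambda^{a,b}$ can be identified with fixed vector spaces so that the product, the involution and a choice of $\kappa$ are continuous in $q$.*

*Proof.* At $q_0$, choose a basis of $V_\lambda$ consisting of monomials in the $F_i$ applied to a highest weight vector. Inner products of such vectors are continuous in $q$. So the same monomials give a basis near $q_0$, in which the generators act by continuous matrices.

The $U_L$-invariant vectors form the kernel of the $E_j$, $j\neq s$, on the zero weight space. This kernel has constant dimension, so it varies continuously. Hence each element of $B$ at $q_0$ extends to a family $b_q$ such that $b_q(u)$ and $b_q^*(u)=\overline{b_q(S(u)^*)}$ are continuous for every word $u$ in the generators.

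At $q_0$, choose a basis of $\mathfrak p$ by applying monomials in the $\operatorname{ad}E_j$ to $E_s$ and monomials in the $\operatorname{ad}F_j$ to $F_sK_s$, with $j\ne s$. The classes $[db]=b|_{\mathfrak p}$ span $\mathfrak p^*$. Pairing with finitely many families $b_q$ therefore shows three things:

* the same expressions give a basis of $\mathfrak p$ near $q_0$;
* the generators of $U_L$ act continuously in this basis;
* the involution $[db]\mapsto[db^*]$ of $\Lambda^1$ is continuous.

By Lemma 1(a), each element of the ideal of relations at $q_0$ extends to a continuous family of relations. By (F3), that ideal has constant dimension in each bidegree. It thus varies continuously, and so does the quotient $*$-algebra $\Lambda$.

Finally, the invariant line in $\Lambda^{1,1}$ is a kernel of constant dimension, so it has a continuous real generator. ∎

Choose a nonzero functional $\int$ on the line $\Lambda^{M,M}$ with $\int\omega^*=\overline{\int\omega}$. For $k=a+b\le M$, define a Hermitian form on $\Lambda^{a,b}$ by
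$$Q_{a,b}(\alpha,\beta)=i^k\int\alpha^*\kappa^{M-k}\beta.$$
Changing $\kappa$ or $\int$ multiplies it by a nonzero real number. So nondegeneracy and definiteness do not depend on these choices.

**Proposition 6.** *Every $Q_{a,b}$ is nondegenerate for every $q>0$.*

*Proof.* We use ascending induction on $b$ and, for fixed $b$, descending induction on $a$. Each step treats all $q$ at once. If $a+b=M$, the claim is Lemma 4.

Let $k=a+b<M$. Assume that $Q_{a+1,b}$ and $Q_{a,b-1}$ are nondegenerate for all $q$, with the convention $\Lambda^{a,-1}=0$.

*Step 1: definiteness in bidegree $(a+1,b)$.* We have
$$Q_{a+1,b}(\kappa\gamma,\kappa\gamma')=-Q_{a,b-1}(\gamma,\gamma').$$
So $\kappa\Lambda^{a,b-1}$ is a nondegenerate subspace of $\Lambda^{a+1,b}$ of constant dimension. Its $Q_{a+1,b}$-orthogonal complement $P$ is also nondegenerate. By Lemma 4,
$$P=\{\beta\in\Lambda^{a+1,b}:\kappa^{M-k}\beta=0\},$$
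which is the space of primitive forms.

By Lemma 5, $P$ and the form on it vary continuously with $q$. At $q=1$ this form is definite, by the classical Hodge–Riemann relations for an exterior algebra. Since it never degenerates, it is definite for all $q$.

*Step 2: nondegeneracy in bidegree $(a,b)$.* The fibre $\Lambda$ is a left comodule $*$-algebra over the compact quantum group algebra $\mathcal O_q(L)$. Choose a basis $(\xi_j)$ of $\Lambda^{1,0}$ in which the coaction has a unitary matrix. Then $\sum_j\xi_j^*\xi_j$ is invariant, so it equals $\tau\kappa$ for a scalar $\tau$.

Let $\alpha$ lie in the radical of $Q_{a,b}$. By Lemma 4, $\kappa^{M-k}\alpha=0$. Since $\kappa$ is central, each $\xi_j\alpha$ lies in $P$. Moreover,
$$\sum_jQ_{a+1,b}(\xi_j\alpha,\xi_j\alpha)=(-1)^ki^{k+1}\tau\int\alpha^*\kappa^{M-k}\alpha=0.$$
By Step 1, $\xi_j\alpha=0$ for every $j$. As $a<M$, it follows that $\Lambda^{M-a,0}\alpha=0$. Lemma 4 now gives $\alpha=0$. ∎

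**Proof of Theorem B.** By Proposition 6, the map $\kappa^{M-k}:\Lambda^k\to\Lambda^{2M-k}$ is injective. It is bijective by dimension. Takeuchi's equivalence gives the same statement for $\Omega$. Thus $\kappa$ defines a Kähler structure for every $q$.

The Hodge map $\ast$ and the conjugate symmetric metric
$$g_\kappa(\omega,\nu)=\ast(\ast(\omega^*)\wedge\nu)$$
of [O, DOS3] are therefore defined for every $q$. The map $\ast$ is given by Weil's formula on the Lefschetz decomposition. By Lemma 5, it is continuous in $q$ on $\Lambda$.

The Hermitian form that $g_\kappa$ induces on $\Lambda$ is nondegenerate, by Lemma 4 and the invertibility of $\ast$. So the property that one of $\pm\kappa$ makes this form positive definite is locally constant in $q$. The property holds at $q=1$, hence for all $q$. Positivity on the fibre is equivalent to positivity of the metric (§2.3). ∎

**Remark.** Theorem B removes the hypothesis that $q$ be near $1$ from the results of [DOS2, DOS3] on these spaces. Theorem A covers the spin Dirac operators of [DOS2, Appendix B], which are twists by line bundles. It also covers $\mathcal F=\Omega^{a,0}$. The Kähler identity $\Delta_d=2\Delta_{\bar\partial}$ of [O] then shows that $d+d^*$ has compact resolvent.

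## 5. Connes' distance

By (2) we may assume $q>1$, provided we allow $\Omega^{0,1}$ to be either of $\Gamma(\mathfrak u_\pm)$.

Let $\mathcal B$ be the $C^*$-completion of $B$. For $a\in\mathcal B$ put $\operatorname{Lip}(a)=\|[D,a]\|$. This is infinite unless $a$ preserves the domain of $D$ and has bounded commutator with it. We claim that
$$\|E_s\triangleright b\|\le C\operatorname{Lip}(b)\qquad(b\in B).\tag{10}$$

For $y\in B=\Omega^{0,0}$, the vector $[D,b]y$ has squared norm $h(y^*g(\bar\partial b,\bar\partial b)y)$. Since $h$ is faithful on $\mathcal B$, this gives $\|g(\bar\partial b,\bar\partial b)\|\le\operatorname{Lip}(b)^2$. If $\Omega^{0,1}=\Gamma(\mathfrak u_+)$, then (10) follows from (3). In the other case, apply the same argument to $b^*$ and use $(E_s\triangleright b)^*=-F_sK_s\triangleright b^*$.

The main estimate is a spectral gap on line bundles that grows exponentially with the degree.

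**Lemma 7.** *Let $n\ge0$ and $\lambda\ne n\varpi$. If $x\in V_\lambda$ has weight $n\varpi$ and $E_jx=0$ for all $j\ne s$, then*
$$\|E_sx\|\ge cq^n\|x\|.$$

*Proof.* Assume $\|x\|=1$. The vector $x$ spans a one-dimensional $U_L$-module.

We first show that $\lambda-n\varpi$ is dominant. This is a statement about branching, so we may take $q=1$. Let $V^{\mathfrak l}_\lambda$ be the irreducible $\mathfrak l$-module of highest weight $\lambda$. Then $V_\lambda$ is an $\mathfrak l$-quotient of $\operatorname{Sym}(\mathfrak u_-)\otimes V_\lambda^{\mathfrak l}$. It contains the character $n\varpi$, so $V^{\mathfrak l}_{\lambda-n\varpi}$ occurs in $\operatorname{Sym}(\mathfrak u_+)$. Since $\mathfrak u_+$ is abelian, an $\mathfrak l$-highest vector of $\operatorname{Sym}(\mathfrak u_+)$ is a $\mathfrak g$-highest vector of $\operatorname{Sym}(\mathfrak g)$. Its weight is therefore dominant.

It follows that $|\lambda|\ge n+1$, and that each summand over $\alpha>0$ in (6) is at least as large for $\lambda$ as for $n\varpi$. The summand $\alpha=\theta$ gives
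$$\chi_\lambda-\chi_{n\varpi}\ge cN_\lambda^4.\tag{11}$$

On the other hand, (5) gives
$$\chi_\lambda=\sum_{i,j}q^{2(\rho,\nu_j)}\|K_{\nu_i}e_{ij}x\|^2.$$
Let $U_L'$ be generated by $E_k,F_k,K_k^{\pm1}$ for $k\ne s$. As $U_L'$-modules, $\mathfrak u_+x$ and $\mathfrak u_+\mathfrak u_+x$ are quotients of $\mathfrak u_+$ and $\mathfrak u_+^{\otimes2}$. So a fixed element of $U_L'$ acts on them with norm bounded independently of $n$ and $\lambda$. Also, $K_{\nu_i}$ acts on $e_{ij}x$ by a constant times $q^{n\ell(\nu_i)}$.

We sort the terms by the level of $e_{ij}$.

* *Level 0.* Here $e_{ij}x=\delta_{ij}x$, and these terms sum to $\chi_{n\varpi}$.
* *Level 1.* Here $e_{ij}x=uE_sx$ for a fixed $u\in U_L'$, and $\ell(\nu_i)\le0$. These terms are at most $C\|E_sx\|^2$.
* *Level 2.* Here $e_{ij}x$ is a fixed sum of vectors $uE_su'E_sx$ with $u,u'\in U_L'$, and $\ell(\nu_i)=-1$. By Lemma 2(a), these terms are at most $Cq^{-2n}\cdot q^nN_\lambda^2\|E_sx\|^2$.

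Since $N_\lambda^2\ge q^n$, we obtain
$$\chi_\lambda-\chi_{n\varpi}\le Cq^{-n}N_\lambda^2\|E_sx\|^2.$$
With (11) this gives $\|E_sx\|^2\ge cq^nN_\lambda^2\ge cq^{2n}$. ∎

The lemma extends at once to orthogonal sums of modules $V_\lambda$ with $\lambda\neq n\varpi$.

Let $f$ be a unit highest weight vector of $V_\varpi$, and let $f_n=f^{\otimes n}\in V_{n\varpi}$. Put $\zeta=t_{f,f}$, so that $\zeta^n=t_{f_n,f_n}$. Define states
$$\varphi_n(a)=\langle\zeta^n,a\zeta^n\rangle/\|\zeta^n\|_2^2.$$
Thus $\varphi_0=h$.

**Lemma 8.** *For all $b\in B$ and $n\geq0$,*
$$|\varphi_n(b)-\varepsilon(b)|\le Cq^{-n}\|E_s\triangleright b\|.$$

*Proof.* Write $b=t_{w,v}$, where $v$ is a $U_L$-invariant vector in a finite-dimensional unitary module $V$. Replacing $w$ by its component of weight zero averages $b$ over a torus of $*$-automorphisms commuting with $\triangleright$. This preserves $\varphi_n(b)$ and $\varepsilon(b)$, and it does not increase $\|E_s\triangleright b\|$. So we may assume that $w$ has weight zero.

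By weights, the component of
$$b\zeta^n=t_{w\otimes f_n,\,v\otimes f_n}$$
in $\overline{V_{n\varpi}}\otimes V_{n\varpi}$ is a multiple of $\zeta^n$. It is therefore $\varphi_n(b)\zeta^n$. Hence Lemma 7 applies to $y_n=(b-\varphi_n(b))\zeta^n$. By (4), $E_s\triangleright y_n=(E_s\triangleright b)\zeta^n$, and so
$$\|y_n\|_2\le Cq^{-n}\|E_s\triangleright b\|\,\|\zeta^n\|_2.$$

Right multiplication by $\zeta$ is bounded for $\|\cdot\|_2$, since elements of $A$ are analytic for the modular group of $h$. Moreover $\|\zeta^{n+1}\|_2\ge\|\zeta\|_2\|\zeta^n\|_2$, by (1) and the inclusion $V_{(n+1)\varpi}\subset V_{n\varpi}\otimes V_\varpi$. Thus
$$|\varphi_{n+1}(b)-\varphi_n(b)|=\frac{|\langle\zeta^{n+1},y_n\zeta\rangle|}{\|\zeta^{n+1}\|_2^2}\le Cq^{-n}\|E_s\triangleright b\|.\tag{12}$$

It remains to identify the limit. Let $\Pi_n$ be the projection of $V\otimes V_{n\varpi}$ onto its $V_{n\varpi}$-isotypic part. Evaluating the component $\varphi_n(b)\zeta^n$ at $1\in U$ gives
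$$\varphi_n(b)=\langle w\otimes f_n,\Pi_n(v\otimes f_n)\rangle.$$
Since $E_s(v\otimes f_n)=E_sv\otimes f_n$, Lemma 7 gives
$$\|(1-\Pi_n)(v\otimes f_n)\|\le Cq^{-n}\|E_sv\|.$$
Hence $\varphi_n(b)\to\langle w,v\rangle=\varepsilon(b)$. Summing (12) completes the proof. ∎

**Proof of Theorem C.** Put $\beta_n=(\mathrm{id}\otimes\varphi_n)\Delta$. This map is a contraction on $\mathcal B$. It has finite rank, because $\varphi_n$ vanishes on all but finitely many Peter–Weyl components. Also $\beta_0(a)=h(a)1$. We claim that
$$\|a-\beta_n(a)\|\le Cq^{-n}\operatorname{Lip}(a)\qquad(a\in\mathcal B).\tag{13}$$

The unitary $x\otimes\omega\mapsto\omega_{(-1)}x\otimes\omega_{(0)}$ on $L^2(A)\otimes L^2(\Omega^{0,\bullet})$ commutes with $1\otimes D$ and conjugates $1\otimes a$ to $\Delta(a)$. So $\|[1\otimes D,\Delta(a)]\|=\operatorname{Lip}(a)$.

Let $\psi=\langle x,\cdot\,y\rangle$, where $x,y\in A$ are unit vectors of $L^2(A)$, and put $a_\psi=(\psi\otimes\mathrm{id})\Delta(a)$. Then $\operatorname{Lip}(a_\psi)\le\operatorname{Lip}(a)$. The map $a\mapsto a_\psi$ sends $B$, and hence $\mathcal B$, into a finite-dimensional subspace of $B$. By Lemma 8 and (10),
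$$|\psi(a-\beta_n(a))|=|\varepsilon(a_\psi)-\varphi_n(a_\psi)|\le Cq^{-n}\operatorname{Lip}(a).$$
Taking the supremum over $x$ and $y$ proves (13).

By (13) with $n=0$, the set $\{a:\operatorname{Lip}(a)\le1,\ h(a)=0\}$ is bounded. For every $n$ it lies within $Cq^{-n}$ of a bounded subset of a finite-dimensional space. It is therefore totally bounded. By Rieffel's criterion [R, Theorem 1.8], this is equivalent to the statement that the distance
$$\operatorname{dist}(\varphi,\varphi')=\sup\{|\varphi(a)-\varphi'(a)|:\operatorname{Lip}(a)\le1\}$$
induces the weak-$*$ topology on the state space. ∎
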